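\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{qst}[Thm]{Question}
\newtheorem{ntn}[Thm]{Notation}
\newtheorem{exa}[Thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Zh}{\mathcal{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fr}{*_{\mathrm{r}}}
\newcommand{\Cr}{C^*_{\mathrm{r}}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
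\newcommand{\bone}{\beta_1^{(2)}}

\title[Free absorption and the first $\ell^2$-Betti number]{A free absorption
theorem for C*-algebras of groups with positive first $\ell^2$-Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L09, 46L54}

\begin{document}

\begin{abstract}
Let $G$ be a finitely presented ICC group with positive first $\ell^2$-Betti
number. Let $A$ be a separable unital nuclear C*-algebra with a faithful
tracial state, satisfying the UCT, and with $K_0(A)=\Z\cdot[1_A]$ and
$K_1(A)=0$. Then $A\fr\Cr(G)\cong\Cr(G)$. Among finitely presented sofic groups,
both conditions on $G$ are necessary.

The isomorphism persists when arbitrary separable tracial C*-algebras are
amalgamated with $\Cr(G)$ along suitable subgroups. The case $G=F_2$ contains
the theorem of Hirshberg and Phillips on infinite reduced free products.

For example, $\Cr(G)$ freely absorbs the Jiang-Su algebra whenever $G$ has a
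finite presentation with at least two more generators than relators.
\end{abstract}

\maketitle

\section{Introduction}

We prove a free absorption theorem for C*-algebras which are not given as free
products. Hirshberg and Phillips \cite[Theorem~3.1]{HP} showed that
\begin{equation}\label{Eq_abs}
A\fr D\cong D
\end{equation}
when $D$ is an infinite reduced free product of separable tracial C*-algebras,
subject to a mild condition on atoms, and $A$ is a direct limit of one
dimensional NCCW complexes with the K-theory of~$\C$. We replace the free product
decomposition of $D$ by a cohomological hypothesis. For instance, with $\Zh$ the
Jiang-Su algebra, we obtain
\[
\Zh\fr\Cr(G)\cong\Cr(G)
\]
for every one relator group $G$ on at least three generators, whether or not $G$
splits as a free product.

The theorem of Hirshberg and Phillips is modelled on a von Neumann algebra result
of Dykema and R\u{a}dulescu~\cite{DR}. It has since been strengthened in two ways.
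OpenAI's proof that the free group factors are isomorphic~\cite{OA} introduced
flows built from $\ell^2$-cocycles. Building on it, Shlyakhtenko
\cite[Theorem~5.2]{ShSemi} showed that $D$ may be the free product of just two
algebras containing Haar unitaries. Elliott, Li, and Niu~\cite{ELN} classified
stabilized free products of nuclear algebras, and as a consequence $A$ may be any
nuclear algebra with the UCT and the K-theory of~$\C$. In both results $D$ is a
free product from the outset. For von Neumann algebras, cocycles satisfying a
regularity condition are integrated in~\cite{Lim}, in connection with limit
groups.

Let $A$ be separable, unital, and nuclear, with a faithful tracial state. Assume
that $A$ satisfies the UCT, that $K_0(A)=\Z\cdot[1_A]$, and that $K_1(A)=0$. Our
main theorems give~(\ref{Eq_abs}) in each of the following situations.
\begin{enumerate}
\item\label{I_one} $D=\Cr(G)$, where $G$ is finitely presented, ICC, and
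$\bone(G)>0$.
\item\label{I_two} $D$ is obtained from $\Cr(G)$ by amalgamating arbitrary
separable tracial C*-algebras along finitely generated subgroups
$H_1,\ldots,H_r$. Here $G$ is nonamenable, ICC, and finitely presented relative to
these subgroups, and some cocycle $G\to\ell^2(G)$ is unbounded on $G$ but bounded
on each~$H_i$.
\end{enumerate}
The algebras $D$ of \cite{HP} and \cite[Theorem~5.2]{ShSemi} fall
under~(\ref{I_two}), with $G=F_2$. No decay of the cocycle is assumed, and no
exactness or approximation property.

For finitely presented sofic groups, (\ref{I_one}) is optimal: $\Cr(G)$ freely
absorbs $\Zh$ if and only if $G$ is ICC and $\bone(G)>0$
(Proposition~\ref{P_converse}). We have not been able to remove finite
presentation from~(\ref{I_one}); see Question~\ref{Q_fp}.

The main difficulty is that a general $\ell^2$-cocycle is too rough to be
integrated. The closest earlier work is that of Shlyakhtenko~\cite{ShBetti}. For
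finitely presented groups, he improves cocycles by intersecting the space of
cocycles with a random coordinate subspace, obtained from a Gaussian process, and
then averaging. This yields a quadratic inequality on the generators, and from it
embeddings of $L(G)$ in $L(G)*L(F_\infty)$ with estimates in $L^2$. We need
automorphisms of a C*-algebra, with estimates in norm. We borrow his device of
intersecting and averaging, but take the random subspace from a Poisson process of
cuts of the Cayley graph \emph{both of whose sides are connected}. The resulting
cocycle is, for every $g$ at once, exponentially concentrated near the geodesics
from $e$ to $g$ in a suitable pseudometric (Proposition~\ref{P_cocycle}). Its flow
is then given by norm convergent power series.

A second difficulty is that $\bone(G)$ may be small, so that a single flow may
reach only a small part of a free semicircular element. We compose many flows,
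driven by different semicircular elements, and identify the outcome by a sequence
of rotations in the manner of Lindeberg's proof of the central limit theorem. An
approximate intertwining finishes the proof.

Section~\ref{S_prelim} constructs the cocycles and their flows.
Section~\ref{S_main} proves the main theorems and derives some corollaries.
Section~\ref{S_open} contains the converse and open questions.

\begin{ntn}
All C*-algebras are unital and come with a faithful tracial state, always
written~$\tau$. Reduced free products are taken with respect to these states.
Automorphisms and isomorphisms preserve $\tau$ unless we say otherwise. We fix
free standard semicircular elements $s_0,s_1,s_2,\ldots$, and let $Q$ be the
C*-algebra they generate. Thus $Q\cong C([0,1])^{\fr\infty}$, using Lebesgue
measure.

We identify $\ell^2(G)$ with $L^2(L(G))$. On the real group ring $\R G$, the
symbol $\|\cdot\|$ denotes the norm of $\Cr(G)$. A \emph{cocycle} is a map
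$c\colon G\to\ell^2(G,\R)$ such that $c(gh)=c(g)+g\,c(h)$. It is bounded on a
subgroup $H$ if and only if there is $\zeta\in\ell^2(G,\R)$ with
$c(h)=h\zeta-\zeta$ for $h\in H$.
\end{ntn}

\section{Preliminaries}\label{S_prelim}

We quote two theorems. The first is a one sided form of Elliott's intertwining
argument.

\begin{Thm}[{\cite[Proposition~1.2]{ShSemi}}]\label{T_int}
Let $B\subseteq C$ be a unital inclusion of separable C*-algebras. Suppose that
for every finite $F\subseteq B$, every $z\in C$, and every $\ep>0$, there is an
automorphism $\theta$ of $C$ such that $\|\theta(x)-x\|<\ep$ for $x\in F$ and
$\dist(z,\theta(B))<\ep$. Then $B\cong C$.
\end{Thm}

\begin{Thm}[\cite{ELN}]\label{T_ELN}
Let $A$ be separable and nuclear, satisfy the UCT, and have
$K_0(A)=\Z\cdot[1_A]$ and $K_1(A)=0$. Then $A\fr Q\cong Q$.
\end{Thm}

This is the theorem on stabilization of a nuclear core in~\cite{ELN}, applied to
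$A$ and $C([0,1])$. We use it only to pass from $Q$ to $A$ at the very end.

The next lemma is a variant of the free Burkholder--Gundy inequality of Biane and
Speicher~\cite{BS}.

\begin{Lemma}\label{L_BG}
Let $N_1,\ldots,N_m$ be free subalgebras of a tracial von Neumann algebra. Let
$x_k\in N_k$ satisfy $\tau(x_k)=0$, and let $u_{k-1}$ be a unitary in
$W^*(N_1,\ldots,N_{k-1})$. Then
\[
\Bigl\|\sum_k x_ku_{k-1}\Bigr\|\le7\Bigl(\sum_k\|x_k\|^2\Bigr)^{1/2}.
\]
\end{Lemma}

\begin{proof}
It suffices to treat nonzero selfadjoint $x_k$, with the constant $\pi$ in place
of~$7$. We may assume that the $N_k$ are von Neumann algebras. Let $t$ and
$\vartheta$ be independent and uniformly distributed in $[-1,1]$ and
$[-\frac\pi2,\frac\pi2]$, and put
$N_k'=N_k\mathbin{\overline\otimes}L^\infty(t,\vartheta)$. Define
\[
z_k=e^{i\vartheta}\operatorname{sgn}\bigl(\|x_k\|^{-1}x_k-t\bigr)\in N_k'.
\]
Since $\tau(x_k)=0$, this is a Haar unitary. Its expectation onto $N_k$ is
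$\frac2\pi\|x_k\|^{-1}x_k$. In the free product of the $N_k'$, the element
$z_ku_{k-1}$ is a Haar unitary free from $W^*(N_1',\ldots,N_{k-1}')$. So these
elements are free Haar unitaries, and Haagerup's inequality~\cite{Hg} gives
\[
\Bigl\|\sum_k\|x_k\|z_ku_{k-1}\Bigr\|\le2\Bigl(\sum_k\|x_k\|^2\Bigr)^{1/2}.
\]
Now apply the expectation onto $W^*(N_1,\ldots,N_m)$.
\end{proof}

For a C*-algebra $B$, put $B^{\mathrm e}=B\otimes_{\min}B^{\mathrm{op}}$ and
$(a\otimes b)\#x=axb$. Call $Y\in B^{\mathrm e}$ \emph{real} if it is fixed by the
conjugate linear involution $a\otimes b\mapsto b^*\otimes a^*$, which preserves
products and adjoints. Let $s$ be a standard semicircular element free from~$B$.
Writing $s=l+l^*$ with $l^*bl=\tau(b)$ for $b\in B$, one gets
\[
\|Y\#s\|\le\|(\id\otimes\tau)(YY^*)\|^{1/2}+\|(\tau\otimes\id)(YY^*)\|^{1/2};
\]
see \cite[Section~2]{ShSemi}. So $Y\#s$ is defined for all $Y\in B^{\mathrm e}$.
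If $Y$ is real, then $Y\#s$ is selfadjoint and
\begin{equation}\label{Eq_Kh}
\|Y\#s\|\le2\|(\id\otimes\tau)(YY^*)\|^{1/2}.
\end{equation}

\begin{Lemma}\label{L_rot}
In $B\fr Q$, put $P_k=C^*(B,s_1,\ldots,s_k)$. Let $Y_k\in P_{k-1}^{\mathrm e}$ be
real, for $k=1,\ldots,n$. Put $\Gamma=\sum_kY_kY_k^*$, and let $K>\|\Gamma\|$.
Then there is an automorphism $\beta$ of $B\fr Q$ which fixes $B$ pointwise and
satisfies
\[
\beta(K^{1/2}s_0)=\sum_{k=1}^nY_k\#s_k+(K-\Gamma)^{1/2}\#s_0 .
\]
\end{Lemma}

\begin{proof}
Put $W_k=K-\sum_{j\le k}Y_jY_j^*$. For $k\ge1$ let $z=W_k^{-1/2}Y_k$, and define
\[
U=\begin{pmatrix}W_{k-1}^{-1/2}W_k^{1/2}&0\\0&(1+z^*z)^{-1/2}\end{pmatrix}
\begin{pmatrix}1&z\\-z^*&1\end{pmatrix}\in M_2(P_{k-1}^{\mathrm e}).
\]
Then $U$ is invertible and $UU^*=1$, so $U$ is unitary. Its entries are real. The
two elements $s_i'=U_{i1}\#s_0+U_{i2}\#s_k$ form a $P_{k-1}$-valued semicircular
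system in the sense of~\cite{ShA}. Since $UU^*=1$, its covariance is
$E_{P_{k-1}}(s_i'xs_j')=\delta_{ij}\tau(x)$, the same as that of $(s_0,s_k)$.
Applying $U^*$ recovers $s_0$ and~$s_k$. So there is an automorphism $\beta_k$
which fixes $P_{k-1}$ and all $s_j$ with $j>k$, and sends $(s_0,s_k)$ to
$(s_1',s_2')$. It satisfies
\[
\beta_k(W_{k-1}^{1/2}\#s_0)=Y_k\#s_k+W_k^{1/2}\#s_0 .
\]
Take $\beta=\beta_n\circ\cdots\circ\beta_1$.
\end{proof}

We turn to cocycles. A \emph{length function} is a symmetric subadditive map
$\ell\colon G\to[0,\infty)$ with $\ell(e)=0$. It need not be proper. The number
\[
\rho_g(h)=\ell(h)+\ell(h^{-1}g)-\ell(g)\ge0
\]
measures how far $h$ is from lying on a geodesic from $e$ to~$g$.

\begin{Def}\label{D_contr}
A cocycle $c$ is \emph{controlled} if there are a length function $\ell$ and
constants $\kappa,C>0$ such that
\[
\sum_{h\in G}|c(g)(h)|^2e^{\kappa\rho_g(h)}\le C(1+\ell(g))
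\qquad\text{for all }g\in G.
\]
\end{Def}

Since $|\rho_g(hk)-\rho_g(h)|\le2\ell(k)$, if $c$ is controlled and $a\in\R G$,
then the cocycle $g\mapsto c(g)a$ is controlled.

Let $\Sigma$ be a finite symmetric generating set of~$G$. The Cayley graph has an
edge $(x,\sigma)$ from $x$ to $x\sigma$ for each $x\in G$ and $\sigma\in\Sigma$.
For $f\colon G\to\R$, put $\nabla f(x,\sigma)=f(x\sigma)-f(x)$. Let $\cD$ be the
Hilbert space of functions with $\nabla f\in\ell^2$, modulo constants. Cocycles
correspond bijectively to elements of $\cD$, by
\begin{equation}\label{Eq_pot}
c(g)(h)=f(h^{-1}g)-f(h^{-1}),
\end{equation}
and $c$ is bounded exactly when $f\in\ell^2(G)+\R$.

Let $f_{x,y}\in\cD$ represent the functional $f\mapsto f(y)-f(x)$, and put
$R(x,y)=\|\nabla f_{x,y}\|_2^2$. This is the free effective resistance; see
\cite{LP}. Clearly $R^{1/2}$ is a left invariant metric, and $R\le1$ on edges.

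\begin{Lemma}\label{L_res}
Let $x,y,h\in G$ and $t\ge0$. The sum of $|\nabla f_{x,y}|^2$ over the edges with
both endpoints in $\{z\colon R(h,z)\le t\}$ is at most $2t$.
\end{Lemma}

\begin{proof}
Write $f=f_{x,y}$. Let $\chi$ be the nearest point retraction of $\R$ onto a
closed interval~$I$. Then
\begin{equation}\label{Eq_clamp}
\|\nabla(\chi\circ f)\|_2^2\le\langle\nabla(\chi\circ f),\nabla f\rangle
=\chi(f(y))-\chi(f(x)).
\end{equation}
Taking $I=[f(y),\infty)$ and $I=(-\infty,f(x)]$ shows that $f(x)\le f\le f(y)$.
So the oscillation of $f_{x,y}$ is $R(x,y)$. Applying this to $f_{h,z}$, we get
\[
|f(z)-f(h)|=|\langle\nabla f_{x,y},\nabla f_{h,z}\rangle|
=|f_{h,z}(y)-f_{h,z}(x)|\le R(h,z).
\]
Now use (\ref{Eq_clamp}) with $I=[f(h)-t,f(h)+t]$.
\end{proof}

A set $U\subseteq G$ \emph{separates} $x$ and $y$ if it contains exactly one of
them. We call $U$ a \emph{bond} if its two \emph{sides} $U$ and $G\setminus U$ are
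nonempty and connected. The first step of the next proof is a construction of
Robertson and Steger~\cite{RS}.

\begin{Lemma}\label{L_bond}
There is a $G$-invariant $\sigma$-finite Borel measure $m$ on the set of bonds
such that $d(x,y)=m(\{U\colon U\text{ separates }x\text{ and }y\})$ satisfies
$R(x,y)^{1/2}\le d(x,y)<\infty$.
\end{Lemma}

\begin{proof}
Let $(\phi(z))_{z\in G}$ be the centered Gaussian process with $\phi(e)=0$ and
$\E|\phi(x)-\phi(y)|^2=R(x,y)$. Let $m_0$ be the image of
$(\pi/2)^{1/2}\,\mathbb P\times dt$ under the map $(\phi,t)\mapsto\{\phi>t\}$. The
increments of $\phi$ are stationary, so $m_0$ is invariant. The sets separating
$x$ and $y$ have measure $R(x,y)^{1/2}$.

Given $V\subseteq G$, consider all pairs $(V',U)$ in which $V'$ is a component of
$V$ and $U$ is a component of $G\setminus V'$. Each such $U$ is a bond, because
every component of $G\setminus V'$ is adjacent to~$V'$. Let $m$ be the integral,
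with respect to $m_0$, of the sum of the point masses at these bonds.

If $V$ separates $x$ and $y$, then so does one of these bonds. Hence
$d\ge R^{1/2}$. An edge which leaves $U$ joins a point of $U\setminus V$ to a
point of~$V'$. It therefore crosses the boundary of $V$, and it determines the
pair $(V',U)$. Hence $d=R^{1/2}$ on edges. Finiteness of $d$ follows from the
triangle inequality, and $m$ is $\sigma$-finite because every bond is crossed by
an edge.
\end{proof}

Fix $\ep>0$, and let $\omega$ be a Poisson process of bonds with intensity
$\ep m$. (Poisson processes of walls were used to construct percolations
in~\cite{MR}.) Two points lie in the same \emph{cell} if no bond of $\omega$
separates them. Write $\Lambda(h)$ for the cell of~$h$. Then
\begin{equation}\label{Eq_two}
\mathbb P(x\in\Lambda(h))=e^{-\ep d(h,x)}.
\end{equation}
Put $\ell(g)=d(e,g)$. Say that a cell \emph{blocks} $g$ if it meets every path
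from $e$ to~$g$.

\begin{Lemma}\label{L_cell}
Let $g,h\in G$.
\begin{enumerate}
\item\label{I_prob} The probability that $\Lambda(h)$ blocks $g$ is at most
$e^{-\ep\rho_g(h)/2}$.
\item\label{I_count} The expected number of cells which block $g$ is at most
$1+\ep\ell(g)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Suppose that a bond of $\omega$ has $e$ and $g$ on one side and $h$ on the other.
The first side is connected and misses $\Lambda(h)$, so $\Lambda(h)$ does not
block~$g$. The set of such bonds has $m$-measure $\rho_g(h)/2$. This
proves~(\ref{I_prob}).

Let $\omega_g$ be the set of bonds of $\omega$ which separate $e$ and~$g$. For a
blocking cell $\Lambda$, let $\omega_g(\Lambda)\subseteq\omega_g$ consist of those
which have $\Lambda$ on the side of~$g$. By the previous paragraph, every bond
outside $\omega_g$ has $\Lambda$ on the side of $e$ and~$g$. So
$\omega_g(\Lambda)$ determines~$\Lambda$.

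Suppose that $\omega_g(\Lambda_1)$ and $\omega_g(\Lambda_2)$ are incomparable.
Then some side of a bond contains $e$ and $\Lambda_1$ and misses $\Lambda_2$, and
some side of another contains $\Lambda_1$ and $g$ and misses~$\Lambda_2$. The
union of these two sides is connected, so $\Lambda_2$ does not block~$g$, a
contradiction. Thus the sets $\omega_g(\Lambda)$ form a chain, and there are at
most $1+|\omega_g|$ of them. This proves~(\ref{I_count}).
\end{proof}

Let $H_1,\ldots,H_r$ be subgroups of $G$, with $r\ge0$. We say that $G$ is
\emph{finitely presented relative to} them if there is a finite symmetric
generating set $\Sigma$ of $G$, containing symmetric generating sets $\Sigma_i$ of
the $H_i$, such that $G$ is presented by finitely many relators together with the
relations which hold within each~$\Sigma_i$. This is automatic if $G$ is finitely
presented and the $H_i$ are finitely generated.

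\begin{Prop}\label{P_cocycle}
Let $G$ be nonamenable and finitely presented relative to $H_1,\ldots,H_r$.
Suppose that some cocycle is unbounded on $G$ and bounded on each~$H_i$. Then
there is a controlled cocycle with the same two properties.
\end{Prop}

\begin{proof}
Put $I=\Sigma\sqcup\{1,\ldots,r\}$, and let $G$ act on $\ell^2(G\times I,\R)$ by
left translation. Let $Z$ be the space of vectors $z$ such that
$z|_{G\times\Sigma}=\nabla f$ for some $f\in\cD$, and
\begin{equation}\label{Eq_cone}
z(x\sigma,i)-z(x,i)=z(x,\sigma)\qquad\text{for }x\in G,\ 1\le i\le r,\
\sigma\in\Sigma_i .
\end{equation}
The cocycles obtained from $Z$ by~(\ref{Eq_pot}) are exactly those which are
bounded on every~$H_i$; the correspondence is $\zeta_i(h)=z(h^{-1},i)$. Let
$Z_0\subseteq Z$ consist of the vectors whose cocycle is bounded on~$G$. It is
closed because $G$ is nonamenable, and $Z_0\ne Z$ by hypothesis. Let $p$ and $p_0$
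be the projections onto $Z$ and~$Z_0$.

The space $Z$ is cut out by the translates of finitely many linear equations: the
equations~(\ref{Eq_cone}), and those saying that $z$ sums to zero around the loops
$\sigma\sigma^{-1}$ and around the finitely many relators. (The relations within
$\Sigma_i$ are taken care of by~(\ref{Eq_cone}).) Choose $L$ such that the
coordinates in any one of these equations are based at points within word
distance $L$ of each other.

Call $x\in G$ \emph{interior} for $\omega$ if the word ball of radius $L$ about
$x$ lies in one cell. Let $q_\omega$ be the projection onto the coordinates based
at interior points, and put $p_\omega=p\wedge q_\omega$. An equation which
involves an interior coordinate has all its coordinates in one cell. Hence the
range of $p_\omega$ is invariant under multiplication by the indicator function
$1_\Lambda$ of any cell, and $p_\omega$ commutes with~$1_\Lambda$.

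The bounded equivariant measurable fields $(T_\omega)$ of operators on
$\ell^2(G\times I)$ form a von Neumann algebra, with the faithful finite trace
\[
\Tr(T)=\sum_{j\in I}\E\langle T_\omega1_{(e,j)},1_{(e,j)}\rangle .
\]
By~(\ref{Eq_two}), $\Tr(1-q_\omega)\to0$ as $\ep\to0$. So we can fix $\ep$ such
that
\[
\Tr(p_\omega)\ge\Tr(p)-\Tr(1-q_\omega)>\Tr(p_0).
\]
The average $\bar p=\E p_\omega$ commutes with $G$ and satisfies
$0\le\bar p\le p$ and $\Tr(\bar p)>\Tr(p_0)$. Its range is therefore not contained
in~$Z_0$. Choose $j\in I$ with $\bar p1_{(e,j)}\in Z\setminus Z_0$, and let $c$ be
the corresponding cocycle. It remains to show that $c$ is controlled.

Fix $g\in G$. Let $v\in\ell^2(G\times I,\R)$ be $\nabla f_{e,g}$, extended by
zero. For $z\in Z$ with potential $f$, we have $\langle z,v\rangle=f(g)-f(e)$. By
equivariance and~(\ref{Eq_pot}),
\[
c(g)(h)=\langle\bar p1_{(h,j)},v\rangle=\E y_h,
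\qquad\text{where}\quad y_h=(p_\omega v)(h,j).
\]
For a cell $\Lambda$, put $t_\Lambda=\|1_\Lambda p_\omega v\|_2^2$. Then
\[
\sum_{h\in\Lambda}y_h^2\le t_\Lambda\le\|1_\Lambda v\|_2^2 .
\]
The vector $1_\Lambda p_\omega v$ lies in $Z$, and its potential increases by
$\langle1_\Lambda p_\omega v,v\rangle=t_\Lambda$ from $e$ to~$g$. This potential
is constant along any path which avoids~$\Lambda$. So $t_\Lambda=0$ unless
$\Lambda$ blocks~$g$.

Next use Minkowski's inequality, (\ref{Eq_two}), and $d\ge R^{1/2}$. Group the
edges $(x,\sigma)$ according to the integer part $n$ of $R(h,x)^{1/2}$, and apply
Lemma~\ref{L_res} with $t=(n+2)^2$. This gives
\[
\bigl(\E t_{\Lambda(h)}^2\bigr)^{1/2}
\le\sum_{x,\sigma}|\nabla f_{e,g}(x,\sigma)|^2e^{-\ep R(h,x)^{1/2}/2}
\le\sum_{n\ge0}2(n+2)^2e^{-\ep n/2}=:C_1 ,
\]
a bound which does not depend on $g$ or~$h$. By the Cauchy--Schwarz inequality,
used twice, and Lemma~\ref{L_cell}(\ref{I_prob}),
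\begin{align*}
|c(g)(h)|^2
&\le\E\Bigl[\frac{y_h^2}{1+t_{\Lambda(h)}}\Bigr]\,
\E\bigl[(1+t_{\Lambda(h)})1_{\{\Lambda(h)\text{ blocks }g\}}\bigr]\\
&\le(1+C_1)\,e^{-\ep\rho_g(h)/4}\,
\E\Bigl[\frac{y_h^2}{1+t_{\Lambda(h)}}\Bigr].
\end{align*}
Finally, $\sum_hy_h^2/(1+t_{\Lambda(h)})\le\sum_\Lambda t_\Lambda/(1+t_\Lambda)$,
which is at most the number of blocking cells. By
Lemma~\ref{L_cell}(\ref{I_count}),
\[
\sum_h|c(g)(h)|^2e^{\ep\rho_g(h)/4}\le(1+C_1)(1+\ep\ell(g)).\qedhere
\]
\end{proof}

We now integrate controlled cocycles. The derivation is the one underlying
\cite{OA,ShSemi}, and the use of analytic vectors goes back to
Voiculescu~\cite{Vo}.

Let $s$ be a standard semicircular element free from $\Cr(G)$. For
$\xi\in\ell^2(G,\R)$, put $X(\xi)=\sum_h\xi(h)hsh^{-1}$. The elements $X(h)$ are
free standard semicircular elements, so $\|X(\xi)\|=2\|\xi\|_2$. They generate a
C*-algebra $\cB$, and $\Cr(G)\fr C^*(s)=\cB\rtimes_{\mathrm r}G$. Elements of
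$\cB g$ are \emph{homogeneous of degree}~$g$. An automorphism is \emph{graded} if
it maps each $\cB g$ onto itself. We use the same terms when $C^*(s)$ is replaced
by~$Q$.

\begin{Prop}\label{P_flow}
Let $c$ be a controlled cocycle. For all sufficiently small $t$, there are graded
automorphisms $\alpha_t$ of $\Cr(G)\fr C^*(s)$, fixing $s$, with the following
properties.
\begin{enumerate}
\item\label{I_g} For $g\in G$, we have $\alpha_t(g)=v_tg$, where $v_t\in\cB$ is a
unitary with real trace and $v_t=1+itX(c(g))+o(t)$ in norm.
\item\label{I_H} If $c(h)=h\zeta-\zeta$ for all $h$ in a subgroup $H$, then
$\alpha_t|_H=\Ad(v_t)|_H$, where $v_t\in\cB$ is a unitary with real trace and
$v_t=1-itX(\zeta)+o(t)$ in norm.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $\cA=\C G*\C[s]$ be the algebraic free product. The formulas
\[
\delta(g)=iX(c(g))g\qquad\text{and}\qquad\delta(s)=0
\]
define a $*$-derivation $\delta\colon\cA\to\Cr(G)\fr C^*(s)$ which preserves
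degrees.

We claim that $\tau\circ\delta=0$. Let $x=g_0sg_1\cdots sg_n$, and put $h_0=e$ and
$h_j=g_0\cdots g_{j-1}$. Then $\delta(x)$ equals
\[
i\sum_{j=0}^nX(h_1)\cdots X(h_j)\,X\bigl(c(h_{j+1})-c(h_j)\bigr)\,
X(h_{j+1})\cdots X(h_n)\,h_{n+1}.
\]
Its trace is zero unless $h_{n+1}=e$. In that case, place the points
$0,1,\ldots,n$ on a circle, and expand the trace over noncrossing pairings. Fix
the index $k$ which is paired with the inserted letter, and fix the pairing of the
other letters; its chords join points with equal labels~$h_j$. The inserted letter
can lie in exactly those arcs $(j,j+1)$ which bound the region, cut out by these
chords, that contains~$k$. Such an arc contributes
$c(h_{j+1})(h_k)-c(h_j)(h_k)$. The function $j\mapsto c(h_j)(h_k)$ does not change
along a chord, so the contributions around the region sum to zero. This proves the
claim. In particular, $\delta$ is skew-symmetric on~$L^2$.

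Let $[g_0,\ldots,g_n]$ be the Wick word with leading term $g_0sg_1\cdots sg_n$;
call $n$ its \emph{order}. These words span $\cA$ and form an orthonormal basis
of~$L^2$. The map $\delta$ reverses the parity of the order and raises the order
by at most one. The part which raises it is $T=\sum_jT_j$, where
\[
T_j[g_0,\ldots,g_n]
=i\sum_hc(g_j)(h)\,[g_0,\ldots,g_{j-1},h,h^{-1}g_j,g_{j+1},\ldots,g_n].
\]
By skew-symmetry,
$\langle\delta x,y\rangle=\langle Tx,y\rangle-\langle x,Ty\rangle$ for
$x,y\in\cA$.

Let $N$ be the diagonal operator with eigenvalue $\sum_{j=0}^n(1+\ell(g_j))$ on
$[g_0,\ldots,g_n]$. Let $\cH_a$ be the completion of $\cA$ for the norm
$\|x\|_{(a)}=\|e^{aN}x\|_2$, and let $|a|\le\kappa/2$. The operator
$e^{aN}T_je^{-aN}$ sends distinct basis vectors to orthogonal vectors. The image
of $[g_0,\ldots,g_n]$ has squared norm
\[
\sum_h|c(g_j)(h)|^2e^{2a(1+\rho_{g_j}(h))}\le e^\kappa C(1+\ell(g_j)).
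\]
There are $n+1\le N$ terms $T_j$ in order $n$, so Cauchy--Schwarz gives
$\|Tx\|_{(a)}\le C_2\|Nx\|_{(a)}$, with $C_2^2=e^\kappa C$. Apply this to $T$ and,
by duality, to its adjoint, using $Ne^{-uN}\le1/u$. We obtain
\[
\|\delta x\|_{(a')}\le\frac{2C_2}{a-a'}\|x\|_{(a)}
\qquad\text{for }0\le a'<a\le\kappa/2 .
\]
Dividing $[a',a]$ into $k$ equal parts, we see that
$\delta^k\colon\cH_a\to\cH_{a'}$ has norm at most $(2C_2k/(a-a'))^k$. So, for
small $t$, the series $e^{t\delta}=\sum_kt^k\delta^k/k!$ converges absolutely as a
map $\cH_{\kappa/2}\to\cH_{\kappa/4}$ and as a map $\cH_{\kappa/4}\to L^2$.
Moreover, $e^{-t\delta}e^{t\delta}x=x$ for $x\in\cA$.

By Bo\.zejko's inequality (\cite{Bo}; see also~\cite{BS}), a homogeneous element
$x$ of order $n$ satisfies $\|x\|\le(n+1)\|x\|_2$. So for $a>0$ and each $g$, the
part of $\cH_a$ of degree $g$ embeds continuously in~$\cB g$. The identity
\[
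\sum_{j=1}^k\tau(x_1\cdots\delta(x_j)\cdots x_k)=0
\]
therefore extends from $\cA$ to homogeneous $x_j\in\cH_{\kappa/4}$. It follows
that $\tau(e^{t\delta}x_1\cdots e^{t\delta}x_k)$ is independent of $t$, for all
$x_1,\ldots,x_k\in\cA$. Thus $e^{t\delta}$ preserves all $*$-moments. Since $\tau$
is faithful, it extends to an endomorphism $\alpha_t$ of $\Cr(G)\fr C^*(s)$, which
preserves the trace and degrees and fixes~$s$. The $L^2$-extension of $\alpha_t$
agrees with $e^{t\delta}$ on~$\cH_{\kappa/4}$. Hence
$\alpha_{-t}\circ\alpha_t=\id$, and $\frac d{dt}\alpha_t(x)=\alpha_t(\delta x)$ in
norm for $x\in\cA$.

Part~(\ref{I_g}) follows, since
$\tau(v_t)=\sum_k(-1)^kt^{2k}\|\delta^kg\|_2^2/(2k)!$ is real.

For~(\ref{I_H}), we have $\delta(h)=-i[X(\zeta),h]$ for $h\in H$. Let $v_t$ solve
$v_t'=-i\alpha_t(X(\zeta))v_t$ with $v_0=1$. Then $\alpha_t(h)$ and $v_thv_t^*$
solve the same linear differential equation, so they agree. As
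$\tau(v_t)=1+o(t)$, multiplying $v_t$ by a scalar of modulus one and of the form
$1+o(t)$ makes its trace real.
\end{proof}

\section{The main theorems}\label{S_main}

In this section, $A$ denotes a separable nuclear C*-algebra which satisfies the
UCT and has $K_0(A)=\Z\cdot[1_A]$ and $K_1(A)=0$. Its faithful tracial state is
arbitrary.

\begin{Thm}\label{T_main}
Let $G$ be a finitely presented ICC group with $\bone(G)>0$. Then
\[
A\fr\Cr(G)\cong Q\fr\Cr(G)\cong\Cr(G).
\]
\end{Thm}

\begin{Thm}\label{T_rel}
Let $G$ be a nonamenable ICC group which is finitely presented relative to
$H_1,\ldots,H_r$. Suppose that some cocycle is unbounded on $G$ and bounded on
each~$H_i$. For each $i$, let $C_i$ be a separable C*-algebra which contains
$\Cr(H_i)$, unitally and compatibly with the traces. Define tracial von Neumann
algebras by
\[
M_0=L(G)\qquad\text{and}\qquad M_i=M_{i-1}*_{L(H_i)}C_i'' ,
\]
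and let $D\subseteq M_r$ be the C*-algebra generated by $\Cr(G)$ and
$C_1,\ldots,C_r$. Then
\[
A\fr D\cong Q\fr D\cong D .
\]
\end{Thm}

Theorem~\ref{T_main} is the case $r=0$ of Theorem~\ref{T_rel}, since a finitely
generated group with $\bone(G)>0$ is nonamenable and has an unbounded
cocycle~\cite{CG,BV}.

Until the end of the proof of Theorem~\ref{T_rel}, we assume its hypotheses. We
fix a controlled cocycle $c$ as in Proposition~\ref{P_cocycle}, and vectors
$\zeta_i$ with $c(h)=h\zeta_i-\zeta_i$ for $h\in H_i$.

The first step is to find a group element at which $c$ is large, not only in
$\ell^2$ but on a spectral subspace of definite trace.

\begin{Lemma}\label{L_large}
There is $K_0\ge1$ such that, for every $\eta>0$, there are $w\in G$ and
$a,b\in\R G$ with
\[
\|a\|<\eta,\qquad\|b\|\le K_0,\qquad\|b\|_2=1,\qquad\text{and}\qquad
\|c(w)a-b\|_2<\eta .
\]
\end{Lemma}

\begin{proof}
Let $\sigma_1,\sigma_2,\ldots$ be independent and uniformly distributed in
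$\Sigma$, and put $w_n=\sigma_1\cdots\sigma_n$. By nonamenability, $1-\E\sigma_1$
is invertible in $\Cr(G)$. So we can add a bounded cocycle to $c$ to get a cocycle
$c_0\ne0$ with $\E c_0(\sigma_1)=0$. Put $\nu^2=\E\|c_0(\sigma_1)\|_2^2>0$. Choose
$b_\sigma\in\R G$ such that $\E b_{\sigma_1}=0$ and
$\E\|c_0(\sigma_1)-b_{\sigma_1}\|_2^2\le\nu^2/16$. Put
$M=\max_\sigma\|b_\sigma\|$.

For the moment, take $L^p$-norms with respect to $\E\otimes\tau$. Both
\[
c_0(w_n)=\sum_{j\le n}w_{j-1}c_0(\sigma_j)\qquad\text{and}\qquad
B_n=\sum_{j\le n}w_{j-1}b_{\sigma_j}
\]
are martingales, and $c-c_0$ is bounded. So, for large $n$,
\[
\|c(w_n)\|_2\ge\tfrac56\nu\sqrt n\qquad\text{and}\qquad
\|c(w_n)-B_n\|_2\le\tfrac13\nu\sqrt n .
\]
Expand $(B_n^*B_n)^2$ in terms of $B_{n-1}$ and the last increment. The terms
which are linear in the increment have mean zero, and $\|B_{n-1}\|_2^2\le M^2n$.
Hence $\|B_n\|_4^4\le\|B_{n-1}\|_4^4+11M^4n$, and so $\|B_n\|_4\le2M\sqrt n$.

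Let $q$ be the spectral projection of $|c(w_n)|$ for the interval
$(\frac14\nu\sqrt n,\infty)$. Writing
$c(w_n)=c(w_n)(1-q)+(c(w_n)-B_n)q+B_nq$, we get
\[
\tfrac56\nu\le\tfrac14\nu+\tfrac13\nu+2M(\E\tau(q))^{1/4}.
\]
Thus $\E\tau(q)\ge d_0:=(\nu/8M)^4$. Fix a value $w$ of $w_n$ for which
$\tau(q)\ge d_0$, and return to the norms given by~$\tau$. Put
\[
a_0=\tau(q)^{-1/2}|c(w)|^{-1}q\qquad\text{and}\qquad b_0=c(w)a_0 .
\]
These elements of $L(G)$ have real coefficients. We have $\|b_0\|_2=1$,
$\|b_0\|\le d_0^{-1/2}$, and $\|a_0\|\le4d_0^{-1/2}/(\nu\sqrt n)$. Take $n$ large,
and use the Kaplansky density theorem to approximate $a_0$ and $b_0$ by elements
of~$\R G$. This proves the lemma with $K_0=2d_0^{-1/2}$.
\end{proof}

For $w\in G$ and $b\in\R G$ with $\|b\|_2=1$ and $\|b\|\le K_0$, define
\[
Z_{w,b}=i(1\otimes w-w^{-1}\otimes1)\sum_hb(h)\,h\otimes h^{-1}
\in\Cr(G)^{\mathrm e}.
\]
This element is real, and $Z_{w,b}\#s=iX(b)w+(iX(b)w)^*$. The representation
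$h\mapsto h\otimes h^{-1}$ has the regular character, so $\|Z_{w,b}\|\le2K_0$.
Write
\[
Z_{w,b}Z_{w,b}^*-2=\sum_{x,g\in G}\Xi(x,g)\,x\otimes g,
\qquad\text{and put}\qquad p_{w,b}(g)=\sum_x|\Xi(x,g)| .
\]
The function $p_{w,b}$ has finite support. Multiplying out, with $\gamma=bb^*$, we
find that
\begin{equation}\label{Eq_prof}
p_{w,b}(g)\le1_{\{g\ne e\}}\bigl(|\gamma(g)|+|\gamma(wgw^{-1})|\bigr)
+|\gamma(gw^{-1})|+|\gamma(wg)| .
\end{equation}
As $\|\gamma\|_2\le K_0$, it follows that $\|p_{w,b}\|_2\le4K_0$.

\begin{Lemma}\label{L_flat}
Let $E\subseteq G$ be finite. In Lemma~\ref{L_large}, we can also require that
$\|p_{w,b}1_E\|_2<\eta$ and $\|c(w)a\|_2=1$.
\end{Lemma}

\begin{proof}
Since $G$ is ICC, it is not a finite union of cosets of centralizers of nontrivial
elements, by B.~H.~Neumann's lemma. So there are arbitrarily large finite sets
$L\subseteq G$ such that $k\mapsto k^{-1}gk$ is injective on $L$ for every
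$g\in E\setminus\{e\}$. Fix such a set with $16K_0^2|E|<\eta^2|L|$. Then apply
Lemma~\ref{L_large} with a tolerance much smaller than~$\eta$.

Choose $k,l\in L$ independently and uniformly, and put $w'=kwl^{-1}$ and $b'=kb$.
For the pair $(w',b')$, the four terms in~(\ref{Eq_prof}) are the values of
$|\gamma|$ at
\[
k^{-1}gk,\qquad wl^{-1}glw^{-1},\qquad k^{-1}glw^{-1},\qquad\text{and}\qquad
wl^{-1}gk .
\]
For $g\in E$, each term which is present has mean square at most $K_0^2/|L|$. So
some choice of $k$ and $l$ gives $\|p_{w',b'}1_E\|_2<\eta$. Also
\[
c(w')a-b'=c(k)a+k(c(w)a-b)+kw\,c(l^{-1})a
\]
is as small as we please in $\ell^2$, because $L$ was chosen before~$a$. Finally,
rescale $a$ by a factor close to~$1$.
\end{proof}

Put $P=\Cr(G)\fr Q$. For finite $F\subseteq G$ and $\ep>0$, call an automorphism
$\theta$ of $P$ \emph{$(F,\ep)$-small} if $\|\theta(g)-g\|<\ep$ for $g\in F$ and,
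for each $i$, there is a unitary $v_i\in P$ with $\|v_i-1\|<\ep$ and
$\theta|_{H_i}=\Ad(v_i)|_{H_i}$. The composition of an $(F,\ep)$-small and an
$(F,\ep')$-small automorphism is $(F,\ep+\ep')$-small.

If $\alpha$ is an automorphism of $\Cr(G)\fr C^*(s)$ which fixes $s$, let
$\alpha^{(k)}$ be the automorphism of $P$ which acts as $\alpha$ on
$\Cr(G)\fr C^*(s_k)$ and fixes every~$s_j$.

\begin{Lemma}\label{L_stage}
Let $E,F\subseteq G$ be finite, and let $\eta>0$. Then there are $w$ and $b$ as
above with $\|p_{w,b}1_E\|_2<\eta$, a graded automorphism $\alpha$ which fixes
$s$, and numbers $\lambda_1,\ldots,\lambda_m\ge0$ with
$\frac12\le\sum_k\lambda_k^2\le1$, such that the following holds. If
$\Theta_k=\alpha^{(1)}\circ\cdots\circ\alpha^{(k)}$, then $\Theta_m$ is
$(F,\eta)$-small and
\[
\Bigl\|\Theta_m(w+w^{-1})-\sum_{k=1}^m\lambda_k\Theta_{k-1}(Z_{w,b}\#s_k)\Bigr\|
<\eta .
\]
\end{Lemma}

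\begin{proof}
Fix $T\ge1$ with $e^{-T/2}<\eta/4$. Apply Lemma~\ref{L_flat} with a tolerance
$\eta'<\eta/56$, on which we impose one more condition below. Let $\alpha_t$ be
the flow of the controlled cocycle $g\mapsto c(g)a$. Take $\alpha=\alpha_t$ with
$t=(T/m)^{1/2}$. All limits below are taken as $m\to\infty$.

Let $v=1+itX(\xi)+o(t)$ be one of the unitaries in Proposition~\ref{P_flow}, so
that $\xi=c(g)a$ or $\xi=-\zeta_ia$. Its trace $\ph$ is real, and
$1-\ph^2=\|v-\ph\|_2^2$. Hence
\[
\ph=1-\tfrac12t^2\|\xi\|_2^2+o(t^2).
\]
Let $\cB_k$, $X_k$, and $v^{(k)}$ be the copies of $\cB$, $X$, and $v$ built
from~$s_k$. Put
\[
\tilde v_k=\Theta_{k-1}(v^{(k)}),\qquad u_k=\tilde v_k\cdots\tilde v_1,
\qquad\text{and}\qquad u_0=1 .
\]
By induction, $\Theta_k(g)=u_kg$ in the first case, and
$\Theta_k|_{H_i}=\Ad(u_k)|_{H_i}$ in the second. Moreover,
\begin{equation}\label{Eq_Duh}
u_m=\ph^m+\sum_{k=1}^m\ph^{m-k}(\tilde v_k-\ph)u_{k-1}.
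\end{equation}

The automorphism $\Theta_{k-1}$ is graded, so it maps
$C^*(\cB_1,\ldots,\cB_{k-1})$ onto itself. Therefore $\Theta_{k-1}(\cB_k)$ is free
from this algebra, and it is contained in $C^*(\cB_1,\ldots,\cB_k)$. So the
algebras $\Theta_{k-1}(\cB_k)$ form a free family, and Lemma~\ref{L_BG} applies
to~(\ref{Eq_Duh}). It gives
\[
\limsup\|u_m-1\|\le\tfrac12T\|\xi\|_2^2+14T^{1/2}\|\xi\|_2 .
\]
Since $\|a\|<\eta'$, we can choose $\eta'$ in advance so that the right hand side
is less than $\eta$ for all $g\in F$ and all~$i$. Then $\Theta_m$ is
$(F,\eta)$-small for large~$m$.

Now take $g=w$, so that $\|\xi\|_2=1$ and $\|\xi-b\|_2<\eta'$. Put
$\lambda_k=t\ph^{m-k}$. Then $\sum_k\lambda_k^2\to1-e^{-T}\in(\frac12,1)$.
By~(\ref{Eq_Duh}),
\[
\Theta_m(w)-\sum_k\lambda_k\Theta_{k-1}(iX_k(b)w)
=\Bigl(\ph^m+\sum_k\ph^{m-k}\Theta_{k-1}\bigl(v^{(k)}-\ph-itX_k(b)\bigr)u_{k-1}
\Bigr)w .
\]
We have $\|v-\ph-itX(b)\|\le2t\eta'+o(t)$. By Lemma~\ref{L_BG}, the norm of the
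right hand side has limit superior at most $e^{-T/2}+14\eta'<\eta/2$. Adding the
adjoint gives the required estimate.
\end{proof}

The next result absorbs a fixed fraction of~$s_0$. The remainder is again a
multiple of $s_0$, which is what allows us to iterate.

\begin{Prop}\label{P_part}
There is $\mu_0<1$ such that, for every finite $F\subseteq G$ and every $\ep>0$,
there are an $(F,\ep)$-small automorphism $\theta$ of $P$, an element $y\in\C G$,
and $\mu\in[0,\mu_0]$, with
\[
\|\theta(y+\mu s_0)-s_0\|<\ep .
\]
\end{Prop}

\begin{proof}
Put $K=4K_0^2+1$ and $\mu_0=(1-1/K)^{1/2}$. Let $J$ be a large integer, and put
$\eta=J^{-2}$. Apply Lemma~\ref{L_stage} $J$ times, obtaining pairs $(w_j,b_j)$.
Write $Z_j=Z_{w_j,b_j}$ and $p_j=p_{w_j,b_j}$. At the $j$-th step, use the finite
set $F\cup\{w_1,\ldots,w_{j-1}\}$, and let $E$ be the union of the supports of
$p_1,\ldots,p_{j-1}$.

Use consecutive blocks of $s_1,s_2,\ldots,s_n$ for the successive steps, and let
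$j(k)$ be the step which uses~$s_k$. Number the automorphisms $\alpha^{(k)}$ and
the weights $\lambda_k$ accordingly, and put
$\Theta_k=\alpha^{(1)}\circ\cdots\circ\alpha^{(k)}$ for $0\le k\le n$. Then
$\Theta_n$ is $(F,J\eta)$-small and fixes~$s_0$. Define
\[
y_0=J^{-1/2}\sum_{j=1}^J(w_j+w_j^{-1})\qquad\text{and}\qquad
Y_k=J^{-1/2}\lambda_k(\Theta_{k-1}\otimes\Theta_{k-1})(Z_{j(k)}).
\]
Each $Y_k$ is a real element of $C^*(G,s_1,\ldots,s_{k-1})^{\mathrm e}$. Each step
after the $j$-th moves $w_j$ by less than~$\eta$. Therefore
\begin{equation}\label{Eq_rec}
\Bigl\|\Theta_n(y_0)-\sum_kY_k\#s_k\Bigr\|\le2J^{3/2}\eta=2J^{-1/2}.
\end{equation}

Put $\Gamma=\sum_kY_kY_k^*$ and $\gamma_0=\frac2J\sum_k\lambda_k^2$. Then
$\|\Gamma\|\le K-1$ and $1\le\gamma_0\le2$, and
\[
\Gamma-\gamma_0=\frac1J\sum_k\lambda_k^2\,
(\Theta_{k-1}\otimes\Theta_{k-1})(Z_{j(k)}Z_{j(k)}^*-2).
\]
All the $\Theta_k$ are graded, so $\tau(\Theta_k(g)\Theta_l(g')^*)=0$ whenever
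$g\ne g'$. Expanding the square, we get
\[
\bigl\|(\id\otimes\tau)\bigl((\Gamma-\gamma_0)^2\bigr)\bigr\|
\le\frac1{J^2}\sum_{i,j=1}^J\langle p_i,p_j\rangle
\le\frac{16K_0^2}J+4K_0\eta\le\frac{20K_0^2}J .
\]
By functional calculus,
$\bigl((K-\Gamma)^{1/2}-(K-\gamma_0)^{1/2}\bigr)^2\le(\Gamma-\gamma_0)^2$. So
(\ref{Eq_Kh}) yields
\begin{equation}\label{Eq_rem}
\bigl\|(K-\Gamma)^{1/2}\#s_0-(K-\gamma_0)^{1/2}s_0\bigr\|\le9K_0J^{-1/2}.
\end{equation}

Let $\beta$ be as in Lemma~\ref{L_rot}, with $B=\Cr(G)$. Put
\[
\theta=\beta^{-1}\circ\Theta_n,\qquad y=K^{-1/2}y_0,\qquad\text{and}\qquad
\mu=(1-\gamma_0/K)^{1/2}\le\mu_0 .
\]
Since $\beta$ fixes $\Cr(G)$, the automorphism $\theta$ is $(F,1/J)$-small. By
(\ref{Eq_rec}) and~(\ref{Eq_rem}),
\[
\|\theta(y+\mu s_0)-s_0\|=\|\Theta_n(y)+\mu s_0-\beta(s_0)\|
\le(2+9K_0)J^{-1/2}.
\]
It remains only to take $J$ large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T_rel}]
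We first claim that, for all $F$ and $\ep$, there is an $(F,\ep)$-small
automorphism $\theta$ of $P$ with $\dist(s_0,\theta(\C G))<\ep$. Choose $n$ with
$2\mu_0^n<\ep/2$. Use Proposition~\ref{P_part} to choose $(\theta_k,y_k,\mu_k)$
successively, for $k=1,\ldots,n$. Put $x_0=s_0$ and
\[
x_k=y_1+\mu_1y_2+\cdots+\mu_1\cdots\mu_{k-1}y_k+\mu_1\cdots\mu_ks_0 .
\]
At the $k$-th step, add the supports of $y_1,\ldots,y_{k-1}$ to $F$, and take the
tolerance so small that $\theta_k$ is $(F,\ep/n)$-small and
$\|\theta_k(x_k)-x_{k-1}\|<\ep/(2n)$. Then
$\theta=\theta_1\circ\cdots\circ\theta_n$ satisfies $\|\theta(x_n)-s_0\|<\ep/2$.
Also $\dist(x_n,\C G)\le2\mu_0^n$. This proves the claim.

Next we extend $\theta$ to $D\fr Q$. Put $N_i=M_i*Q''$. Then $N_0=P''$ and
$N_i=N_{i-1}*_{L(H_i)}C_i''$. Suppose that $\theta$ has been extended to
$N_{i-1}$. Then $\Ad(v_i^*)\circ\theta$ fixes $L(H_i)$, so it extends to $N_i$ by
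the identity on~$C_i''$. Composing with $\Ad(v_i)$ extends $\theta$ to~$N_i$. The
final extension maps $P$ onto itself and acts on $C_i$ as $\Ad(v_i)$, with
$v_i\in P$. It therefore restricts to an automorphism of
$D\fr Q=C^*(P,C_1,\ldots,C_r)$. Since $\|v_i-1\|<\ep$, we have shown:
\begin{quote}
$(*)$ For every finite $F\subseteq D$ and every $\ep>0$, there is an automorphism
$\theta$ of $D\fr Q$ such that $\|\theta(x)-x\|<\ep$ for $x\in F$ and
$\dist(s_0,\theta(D))<\ep$.
\end{quote}

We verify the hypothesis of Theorem~\ref{T_int} for $D\subseteq D\fr Q$. It is
enough to consider a polynomial $z$ in $s_0,\ldots,s_n$ and the elements of~$F$.
For $k=0,\ldots,n$ in turn, apply $(*)$ to the semicircular family
$s_k,s_{n+1},s_{n+2},\ldots$, and extend by the identity on the remaining~$s_j$.
This gives an automorphism $\theta_k$ and an element $y_k\in D$ such that
$\theta_k$ nearly fixes $F\cup\{y_0,\ldots,y_{k-1}\}$, fixes $s_j$ for $j\le n$
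with $j\ne k$, and sends $y_k$ as close as we like to~$s_k$. The composition
$\theta=\theta_0\circ\cdots\circ\theta_n$ nearly fixes $F$ and sends each $y_k$
close to~$s_k$. So $z$ is as close as we like to $\theta(D)$.

Thus $D\cong Q\fr D$. By Theorem~\ref{T_ELN},
\[
A\fr D\cong A\fr Q\fr D\cong Q\fr D\cong D .\qedhere
\]
\end{proof}

We give some consequences, beginning with the way in which the earlier theorems
are recovered.

\begin{exa}\label{E_free}
Let $C_1$ and $C_2$ be separable C*-algebras containing Haar unitaries $u$
and~$v$. Take $G=F_2=\langle u,v\rangle$, with $H_1=\langle u\rangle$ and
$H_2=\langle v\rangle$. Then $D=C_1\fr C_2$. The cocycle given by $c(u)=0$ and
$c(v)=v-1$ is bounded on $H_1$ and~$H_2$. It is unbounded on $G$, since a bounded
cocycle which vanishes on an infinite subgroup is zero. So Theorem~\ref{T_rel}
applies, and we recover \cite[Theorem~5.2]{ShSemi}.

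By the proof of \cite[Lemma~2.6]{HP}, the infinite free products considered there
can be regrouped in this form. So the absorption theorems of~\cite{HP} are also
special cases.
\end{exa}

\begin{Cor}\label{C_def}
Suppose that $G$ has a finite presentation with $n$ generators and at most $n-2$
relators. Then $A\fr\Cr(G)\cong\Cr(G)$.
\end{Cor}

\begin{proof}
We have $\bone(G)\ge1$. The union $N$ of the finite conjugacy classes is an
amenable normal subgroup, so it is finite by~\cite{CG}. Let $V\subseteq\ell^2(G)$
be the orthogonal complement of the $N$-invariant vectors. Counting generators and
relators, the $V$-valued cocycles form a module of von Neumann dimension at least
$2\dim V$. Modulo a coboundary, such a cocycle vanishes on $N$. It then takes
$N$-invariant values, and so is zero. Hence $2\dim V\le\dim V$, which forces
$N=\{e\}$. Now apply Theorem~\ref{T_main}.
\end{proof}

\begin{exa}\label{E_T}
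Let $G$ be as in Theorem~\ref{T_main}, and let $H_1,\ldots,H_r$ be subgroups which
are finite or have property~(T). Every cocycle is bounded on them. So the
conclusion of Theorem~\ref{T_rel} holds for all choices of $C_1,\ldots,C_r$, exact
or not.
\end{exa}

\begin{exa}\label{E_rigid}
Curda, Hua, and Slutsky~\cite{CHS} observed that one may take $A=\Cr(H)$ for any
countable torsion free amenable acyclic group~$H$. They used this to show that
free products of infinite groups are not C*-superrigid. In the same way,
$\Cr(G*H)\cong\Cr(G)$ for every $G$ as in Theorem~\ref{T_main}. If $H$ is
nontrivial, then $G*H\not\cong G$ by Grushko's theorem. So no such $G$ is
C*-superrigid.
\end{exa}

\section{Limitations and open questions}\label{S_open}

At least for sofic groups, neither the ICC condition nor the condition on
$\bone(G)$ in Theorem~\ref{T_main} can be weakened.

\begin{Prop}\label{P_converse}
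Let $G$ be finitely presented and sofic. Then $\Zh\fr\Cr(G)$ and $\Cr(G)$ are
isomorphic as C*-algebras if and only if $G$ is ICC and $\bone(G)>0$.
\end{Prop}

\begin{proof}
One direction is Theorem~\ref{T_main}. Conversely, suppose that the algebras are
isomorphic. Then $G$ is infinite. Since $\Zh$ contains a Haar unitary and $\Cr(G)$
contains a unitary of trace zero, $\Zh\fr\Cr(G)$ has a unique tracial
state~\cite{Av}. So the isomorphism preserves the traces, $L(G)$ is a factor, and
$G$ is ICC.

Moreover, $L(G)\cong\mathcal R*L(G)$, where $\mathcal R$ is the hyperfinite
$\mathrm{II}_1$ factor. Since $G$ is sofic, both free factors are diffuse and
embed in $\mathcal R^\omega$. Such a free product is not strongly
$1$-bounded~\cite{Ju}. On the other hand, by \cite[Theorem~3.2]{ShSofic}, the von
Neumann algebra of an infinite finitely presented sofic group with $\bone=0$ is
strongly $1$-bounded. Hence $\bone(G)>0$.
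\end{proof}

The statement one would most like to have is a positive answer to the following
question. We have neither a proof nor a counterexample.

\begin{qst}\label{Q_fp}
Does Theorem~\ref{T_main} hold for every countable ICC group $G$ with
$\bone(G)>0$?
\end{qst}

Finiteness of the set of relators is used only in Proposition~\ref{P_cocycle},
where it ensures that few relators are cut by the cells. The rest of the proof
applies to any finitely generated nonamenable ICC group with an unbounded
controlled cocycle. For infinitely presented groups, Shlyakhtenko has shown that
$L(G)\cong L(F_2)$ is compatible with $\bone(G)=0$ \cite[Theorem~B]{ShBetti}. So
the proof of Proposition~\ref{P_converse} does not extend to them.

\begin{qst}
Can soficity be removed from Proposition~\ref{P_converse}?
\end{qst}

\end{document}
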